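\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{conj}{Generic Regularity Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{$\Z/2$ harmonic $1$-forms with stable singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the conjecture that, for a generic metric, the branch set of a $\Z/2$ harmonic $1$-form is a $C^1$ submanifold. It fails for an open set of metrics on every closed manifold of dimension at least three.
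\end{abstract}

\section{Introduction}

Divergent sequences of flat $\mathrm{PSL}(2,\mathbb C)$ connections converge, after rescaling, to harmonic $1$-forms which are defined only up to sign. Such a form branches along a set of codimension two. Most of the analysis of these limits assumes that this set is a submanifold, and the assumption has been expected to hold for generic metrics. In this article we show that it does not.

Our setting resembles that of Degeratu and Stern~\cite{DS}. When a manifold does not carry the bundle one needs, they remove a stratified set of codimension two and work on the complement, where the bundle exists and has holonomy $-1$ around the removed set. They did this for spinors, with the positive mass theorem in mind. We do it for a real line bundle, and we let the removed set move with the metric. Its deeper strata then turn out to be stable.

\subsection{The generic regularity conjecture}

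Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, and all metrics are smooth.

\begin{definition}
A \emph{$\Z/2$ harmonic $1$-form} on $(M,g)$ consists of a closed set $Z$ of Hausdorff dimension at most $n-2$, a Euclidean line bundle $\I$ over $M\setminus Z$, and a nowhere vanishing $\I$-valued $1$-form $v$ on $M\setminus Z$, such that
\begin{enumerate}
\item $dv=0$ and $d^*v=0$,
\item $|v|$, extended by zero over $Z$, is H\"older continuous, and
\item $\nabla v\in L^2(M\setminus Z)$.
\end{enumerate}
The \emph{branch set} $B\subset Z$ consists of the points near which $v$ is not of the form $\pm\omega$ with $\omega$ a smooth harmonic $1$-form. A point of $B$ is \emph{irregular} if none of its neighborhoods in $B$ lies in a $C^1$ submanifold of codimension two.
\end{definition}

In particular, neither $B$ nor $Z$ is a $C^1$ submanifold near an irregular point. Ordinary zeros of $v$ do not belong to $B$.

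Taubes introduced these forms in his compactness theorem~\cite{T1} and studied their zero sets in~\cite{T2}. Zhang~\cite{Zh} proved rectifiability of the zero set. The deformation theories of Takahashi~\cite{Tak}, Donaldson~\cite{Don} and Parker~\cite{Par}, for forms and for spinors, start from a branch set which is a submanifold. This hypothesis is motivated by the following conjecture, attributed to Taubes (see~\cite{Tak}).

\begin{conj}
For a generic metric on a closed $3$-manifold, the branch set of every $\Z/2$ harmonic $1$-form is a $C^1$ curve.
\end{conj}

Irregular points are known to occur for special metrics. Taubes and Wu~\cite{TW} found homogeneous examples on $\R^3$, branched along the rays through the vertices of regular polyhedra. Haydys, Mazzeo and Takahashi~\cite{HMT} gave further examples. The question is whether such points can survive all small perturbations of the metric, and we know of no earlier example in which they do.

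\subsection{Excision and the modes of order $r^{-1/2}$}

For comparison, we recall how the argument of~\cite{DS} runs. The holonomy forces the Fourier modes on small normal circles to lie in $\frac12+\Z$. This gives a Hardy inequality and coercivity on the complement of the removed set, and hence harmonic sections there. These sections may grow like $r^{-1/2}$, where $r$ is the distance to the removed set. Such growth obstructs the integration by parts in Witten's proof. It would also violate conditions (2) and (3) above.

We prescribe the removed set for one metric only. For nearby metrics it is a free boundary in a variational problem, whose solutions have no modes of order $r^{-1/2}$. Coercivity comes from an integration by parts on the complement of the original set. Half-integer modes also appear here: they show that a point whose order of vanishing is not a half-integer is irregular.

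\subsection{Main results}

\begin{theoremA}
Every closed connected manifold of dimension $n\ge3$ has a nonempty $C^2$-open set of metrics, each of which admits a $\Z/2$ harmonic $1$-form with irregular points. These points form a set of positive $(n-3)$-dimensional Hausdorff measure.
\end{theoremA}

Thus the conjecture is false on every closed $3$-manifold. The reason is local. Let $T$ be the star with four legs. An energy minimizing map to $T$ determines a two-valued harmonic $1$-form. The tetrahedral example of~\cite{TW}, multiplied by $\R^{n-3}$, comes from a homogeneous map $h:\R^n\to T$, which we describe in Section~\ref{sec:cone}.

\begin{theoremB}
Let $g_j\to g$ in $C^2$ on an open subset of $\R^n$. Let $u_j$ be $g_j$-minimizing maps to $T$ converging in $L^2_{\rm loc}$ to $u$. Suppose that at some point $u$ has a positive multiple of $h$ as a tangent map. Then, for all large $j$, the irregular points of the form associated to $u_j$ have positive $(n-3)$-dimensional Hausdorff measure.
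\end{theoremB}

The phenomenon also occurs near a hyperbolic metric, and for forms that come from actions on trees.

\begin{theoremC}
\begin{enumerate}
\item There is a closed hyperbolic $3$-manifold on which every metric $C^2$-close to the hyperbolic one admits a $\Z/2$ harmonic $1$-form with an irregular point.
\item On the connected sum of three copies of $S^1\times S^2$, the forms of Theorem A can be chosen to come from equivariant harmonic maps to the $4$-valent tree, on which the fundamental group acts freely.
\end{enumerate}
\end{theoremC}

The forms in (2) are limits of flat connections; see Remark~\ref{rem:flat}. A simpler version of our construction gives regular examples, also on manifolds such as spheres which have no nontrivial flat connections.

\begin{theoremD}
Every closed connected manifold of dimension $n\ge3$ has a metric with a $\Z/2$ harmonic $1$-form $v$ whose branch set $B$ is a nonempty smooth submanifold, with $|v|$ comparable to $\dist(\cdot,B)^{1/2}$ near $B$. For $n=3$, $B$ is an unlink with two components.
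\end{theoremD}

Our results concern $1$-forms. We do not address the analogous conjecture for spinors twisted by a generic connection. Nor do we claim that, for the metrics in Theorem A, all $\Z/2$ harmonic $1$-forms have irregular points.

\subsection{Plan of the paper}

Section~\ref{sec:star} relates maps to $T$ and $\Z/2$ harmonic forms, and derives the criterion for irregularity. Section~\ref{sec:cone} contains the two estimates needed for Theorem B. In Section~\ref{sec:coer} we define global models and prove that they persist when the metric is perturbed. In Section~\ref{sec:models} we construct models, using Calabi's argument~\cite{Cal} for a general manifold. The four theorems are proved in Section~\ref{sec:main}.

\section{Harmonic maps to a star}\label{sec:star}

Let
\[
T=\{y\in\R^4 : y^i\ge0,\ y^iy^j=0\text{ for }i\ne j\},
\]
with its path metric. The four half-axes are its \emph{legs}. The signed coordinate along the $i$-th leg is $\hat y^i=y^i-\sum_{j\ne i}y^j$. For every $H^1$ map $u$ to $T$ we have, almost everywhere,
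\begin{equation}\label{eq:hat}
|\nabla u|=|\nabla\hat u^i|,\qquad \hat u^i+\hat u^j\le0\quad(i\neq j).
\end{equation}
A \emph{minimizer} is a map to $T$, not identically zero, which locally minimizes the Dirichlet energy on a connected Riemannian domain. A nonzero harmonic function is a minimizer with values in the union of two legs.

\subsection{Generalities about minimizers}

Define the frequency
\[
N(x,r)=\frac{r\int_{B_r(x)}|\nabla u|^2}{\int_{\partial B_r(x)}|u|^2}.
\]
We use the following results of Gromov and Schoen~\cite{GS}; see also Caffarelli and Lin~\cite{CL}.
\begin{enumerate}
\item[(F1)] Minimizers are locally Lipschitz. Suppose $g_j\to g$ in $C^2$ and $u_j$ are $g_j$-minimizers, bounded in $L^2_{\rm loc}$. Then a subsequence converges, locally uniformly and in $H^1_{\rm loc}$, to zero or to a $g$-minimizer.
\item[(F2)] The function $e^{Cr}N(x,r)$ is nondecreasing for small $r$, with $C$ controlled by the $C^2$ bounds on the metric. On Euclidean space $N(x,\cdot)$ is nondecreasing, and it is constant only if $u$ is homogeneous about $x$. The order $\ord(x)=N(x,0^+)$ is upper semicontinuous, also along sequences as in (F1) with nonzero limit. The normalized rescalings of $u$ at $x$ subconverge to minimizers on $\R^n$ which are homogeneous of degree $\ord(x)$. These are the \emph{tangent maps}.
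\item[(F3)] The set $S=\{\ord>1\}$ is closed and has Hausdorff dimension at most $n-2$. Near any other point, $u$ takes values in two legs $i,j$, and $F=u^i-u^j$ is harmonic.
\end{enumerate}
The local functions $F$ satisfy $|F|=|u|$. They are unique up to sign by unique continuation. Since $S$ does not disconnect, $\{u=0\}$ has empty interior. We also use the standard identity
\begin{equation}\label{eq:growth}
\frac{d}{dr}\log\Big(r^{1-n}\int_{\partial B_r(x)}|u|^2\Big)=\frac{2N(x,r)}{r}+O(1),
\end{equation}
whose error term vanishes for the Euclidean metric.

\subsection{Half-integer modes}

The next lemma uses the Fourier decomposition on normal circles, as in~\cite[Section 2]{DS}.

\begin{lemma}\label{lem:half}
Let $w$ be a minimizer on $\R^n$, $n\ge2$, homogeneous of degree $\beta$. Suppose that, off a linear subspace of codimension two, $|w|$ is locally the absolute value of a harmonic function. Then $\beta\in\frac12\Z$.
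\end{lemma}

\begin{proof}
Use cylindrical coordinates $(r,\theta,y)$ about the subspace. The harmonic function continues to a function with $F(r,\theta+2\pi,y)=\pm F(r,\theta,y)$. So it has a nonzero Fourier mode $F_k(r,y)e^{ik\theta}$ with $0\le k\in\frac12\Z$. The function $G=r^{-k}F_k$ satisfies
\[
G_{rr}+\frac{2k+1}{r}G_r+\Delta_yG=0 .
\]
Thus $G$ is harmonic on $(\R^{2k+2}\setminus0)\times\R^{n-2}$, where $r$ is now the radius in the first factor. Locally $G=O(r^{-k})$. This is small compared with the singular solution $r^{-2k}$, or $|\log r|$ if $k=0$, so the singularity is removable. Hence $G$ is a homogeneous harmonic polynomial, and its degree $\beta-k$ is an integer.
\end{proof}

The following classification is essentially known~\cite{ST,OV}. We include the short proof.

\begin{lemma}\label{lem:liou}
Let $w$ be a minimizer on $\R^n$, $n\ge2$, with $N(0,r)\le\frac32$ for all $r$. Then either $|w|$ is the absolute value of an affine function, or, after a rigid motion,
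\begin{equation}\label{eq:Y}
|w|=c\,|\mathrm{Re}\,(x_1+ix_2)^{3/2}|.
\end{equation}
In particular $w$ has at most three nonzero components, and each of them satisfies
\begin{equation}\label{eq:share}
\lim_{r\to\infty}\ \frac{\int_{\partial B_r}(w^i)^2}{\int_{\partial B_r}|w|^2}\ \ge\ \frac13 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:growth}, $N(x,\infty)$ is the growth rate of $w$, so it does not depend on $x$. We first show, by induction on $n$, that a homogeneous $w$ of degree $\beta\in(1,\frac32]$ has the form \eqref{eq:Y}.

If $n=2$, then $S=\{0\}$ by (F3). Lemma~\ref{lem:half} gives $\beta=\frac32$, and \eqref{eq:Y} follows. Let $n>2$. If $S=\{0\}$, then $F$ is single valued on the simply connected set $\R^n\setminus0$, and $\beta$ would be an integer. So there is a point $p\ne0$ in $S$. A tangent map at $p$ is invariant under translation along $p$, and has degree $\ord(p)\in(1,\beta]$. By induction it has the form \eqref{eq:Y}. Hence $N(p,\cdot)\equiv\frac32$, and $w$ is a translate of a multiple of this tangent map.

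Now let $w$ be general. If $p\in S$, the homogeneous case gives $\ord(p)=\frac32$. Then $N(p,\cdot)$ is constant and \eqref{eq:Y} holds. If $S$ is empty, $F$ is an entire harmonic function of growth at most $\frac32$, so it is affine. The last assertions hold because each component of $\{w\ne0\}$ is mapped to a single leg.
\end{proof}

Applying the lemma to tangent maps shows that $\ord\ge\frac32$ on $S$, for every minimizer.

\subsection{The associated form}

\begin{lemma}\label{lem:form}
Suppose that $(M,g)$ is covered by domains carrying nonconstant minimizers $u$, and that the tensors $d|u|\otimes d|u|$ agree almost everywhere on overlaps. Then there is a $\Z/2$ harmonic $1$-form with $v\otimes v=d|u|\otimes d|u|$. Every point at which one of the maps $u$ has $\ord\notin\frac12\Z$ is irregular.
\end{lemma}

\begin{proof}
Since $\ord\ge\frac32$ on $S$, (F2) and \eqref{eq:growth} give $|u|\le C\dist(\cdot,S)^{3/2}$ locally near $S$. Interior estimates then give
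\[
|\nabla^kF|\le C\dist(\cdot,S)^{3/2-k},\qquad k=1,2.
\]
So $|dF|$, extended by zero over $S$, is H\"older continuous. Let $Z$ be its zero set. It has dimension at most $n-2$, by (F3) and the same bound for the critical set of a nonconstant harmonic function~\cite{Bar}. On $M\setminus Z$, the local forms $dF$ differ by signs. They define a line bundle $\I$ and a closed, coclosed $\I$-valued form $v$.

Let $\Phi$ be smooth and convex, with $\Phi=0$ near $0$ and $0\le\Phi'\le1$. Then $\Phi(|v|^2)$ is smooth on $M$, and Bochner's formula gives
\[
0=\int_M\Delta\Phi(|v|^2)\ge2\int_M\Phi'(|v|^2)\big(|\nabla v|^2+\mathrm{Ric}(v,v)\big).
\]
Letting $\Phi'$ increase to $1$ on $(0,\infty)$, we find $\nabla v\in L^2$.

The last assertion is local. On a small ball $U$ disjoint from $B$ we have $v=\pm dF_0$ with $F_0$ harmonic. On $U\setminus S$, choose the sign of $F$ so that $dF=dF_0$. This set is connected, so $F-F_0$ is constant. Thus $|u|$ is the absolute value of a harmonic function on all of $U$.

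Now suppose that, near $p$, the set $B$ lies in a $C^1$ submanifold of codimension two through $p$. This includes the case $p\notin B$. A closed ball disjoint from the tangent space of this submanifold is eventually disjoint from the rescalings of $B$ at $p$. Harmonic functions with uniform bounds subconverge, so the tangent maps at $p$ satisfy the hypothesis of Lemma~\ref{lem:half}. Hence $\ord(p)\in\frac12\Z$.
\end{proof}

\section{Estimates near the tetrahedral cone}\label{sec:cone}

\subsection{The degree of the cone}

Let $a_1,\dots,a_4\in S^2$ be the vertices of a regular tetrahedron, and let
\[
C_i=\{x\in\R^3: a_i\cdot x>a_j\cdot x\text{ for all }j\ne i\}.
\]
Let $\phi_i>0$ be the first Dirichlet eigenfunction of the triangle $C_i\cap S^2$, normalized in $L^2$. Write its eigenvalue as $\alpha(\alpha+1)$ with $\alpha>0$. Put $h^i=|x|^\alpha\phi_i$ on $C_i$ and $h^i=0$ elsewhere. We regard $h$ as a map $\R^3\times\R^{n-3}\to T$ which is independent of the second factor.

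\begin{lemma}\label{lem:alpha}
We have $\frac32<\alpha<2$.
\end{lemma}

\begin{proof}
The triangle has angles $2\pi/3$. It is therefore strictly contained in a lune of that angle, whose exponent is $\frac32$. The distance $d$ from $a_1$ to a side of its triangle satisfies
\[
\sin d=\frac{a_1\cdot(a_1-a_2)}{|a_1-a_2|}=\sqrt{2/3}.
\]
So the triangle strictly contains the cap $\{a_1\cdot x>1/\sqrt3\}$. This cap is a nodal domain of the harmonic polynomial $3(a_1\cdot x)^2-|x|^2$, so its exponent is $2$. The lemma follows from strict domain monotonicity.
\end{proof}

\subsection{Small components vanish}

Near a point of order at most $\frac32$, a component which is small must vanish identically. Statements of this kind are called clean-up lemmas; see~\cite{OV} for triple junctions. We need one that allows the metric to vary.

\begin{lemma}\label{lem:clean}
Let $u_j\to u\not\equiv0$ as in {\rm(F1)}. Suppose that $x_j\to p$, that $u_j^i(x_j)>0$, and that $u$ has order at most $\frac32$ at $p$. Then $w^i\not\equiv0$ for every tangent map $w$ of $u$ at $p$.
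\end{lemma}

\begin{proof}
Suppose $w^i\equiv0$. After passing to a diagonal subsequence, there are $\rho_j\to0$ such that the normalized rescalings of $u_j$, centered at $x_j$ and at scale $\rho_j$, converge to $w$. Set
\[
\theta_j(r)=\frac{\int_{\partial B_r(x_j)}(u_j^i)^2}{\int_{\partial B_r(x_j)}|u_j|^2}.
\]
Then $\theta_j(s\rho_j)\to0$ uniformly for $s$ in compact subsets of $(0,1]$. On the other hand, $\theta_j(r)=1$ for small $r$, because $u^i_j(x_j)>0$. Let $r_j$ be the largest radius below $\rho_j$ with $\theta_j(r_j)=\frac14$. Then $r_j/\rho_j\to0$.

By (F2), the frequency of $u_j$ at $x_j$ is at most $\frac32+o(1)$ at all radii below $\rho_j$. By \eqref{eq:growth} and (F1), the normalized rescalings at scale $r_j$ subconverge to a minimizer on $\R^n$ with $N(0,\cdot)\le\frac32$. The corresponding function $\theta$ satisfies $\theta(1)=\frac14$, and $\theta(r)\le\frac14$ for $r\ge1$. This contradicts \eqref{eq:share}.
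\end{proof}

\section{Coercivity for the free boundary problem}\label{sec:coer}

On a closed manifold every minimizer with values in $T$ is constant. We therefore use two flat bundles of stars, and join their legs by an interval.

\begin{definition}
A \emph{model} on $M$ is a metric $g_0$ and a Lipschitz function $f:M\to[0,1]$ with the following structure. Write $K_e=f^{-1}(e)$ for $e=0,1$, and $K=K_0\cup K_1$.
\begin{enumerate}
\item[(M1)] There is a compact stratified set $\Gamma\subset K$, whose $\delta$-neighborhood has volume $O(\delta^2)$, such that $K\setminus\Gamma$ is a smooth hypersurface. The function $f$ is harmonic off $K$. Near each point of $K_e\setminus\Gamma$ we have $|f-e|=|F|$, with $F$ harmonic and $dF\ne0$.
\item[(M2)] The sets $K_e$ have disjoint compact neighborhoods $N_e$ with smooth boundary. Over $N_e$ there is a flat bundle with fiber $T$, whose holonomy permutes the legs, and a continuous section $u_0$ with $|u_0|=|f-e|$. Locally, $u_0$ sends the two sides of $K_e\setminus\Gamma$ to different legs.
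\item[(M3)] Some loop in $M\setminus\Gamma$ crosses $K$ transversally an odd number of times.
\end{enumerate}
\end{definition}

Here $\Gamma$ is the removed set. The local forms $\pm df$ define a line bundle on its complement, with holonomy $-1$ along the loop in (M3).

Put $N=N_0\cup N_1$. A \emph{competitor} is a pair $(u,\varphi)$, where $u$ is an $H^1$ section over $N$ and $\varphi\in H^1(M\setminus N)$ is real valued. On $\partial N$ we require that $u$ lie on the closed leg containing $u_0$, with $|u|=\varphi$ on $\partial N_0$ and $|u|=1-\varphi$ on $\partial N_1$. Its energy is
\[
E_g(u,\varphi)=\int_N|\nabla u|^2+\int_{M\setminus N}|\nabla\varphi|^2 .
\]
Truncation to $|u|\le1$ and $0\le\varphi\le1$ preserves the class of competitors and does not raise the energy. The class is weakly closed. So $E_g$ has a minimizer with these bounds, for every $g$.

To a competitor we associate a function $q\in H^1(M\setminus K)$. Let $\hat u$ be the signed coordinate of $u$ along the leg containing $u_0$, and set
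\[
q=\hat u\ \text{ on }N_0\setminus K,\qquad q=\varphi\ \text{ on }M\setminus N,\qquad q=1-\hat u\ \text{ on }N_1\setminus K .
\]
By \eqref{eq:hat}, $E_g(u,\varphi)=\int_{M\setminus K}|\nabla q|^2$.

\begin{lemma}\label{lem:coer}
Every bounded competitor satisfies
\[
E_{g_0}(u,\varphi)\ge E_{g_0}(u_0,f)+\int_{M\setminus K}|\nabla(q-f)|^2 .
\]
Moreover, $(u_0,f)$ is the only bounded minimizer of $E_{g_0}$.
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ vanish on the $\delta$-neighborhood of $\Gamma$ and equal $1$ outside the $2\delta$-neighborhood, with $|\nabla\chi|\le2/\delta$. We integrate by parts on $M\setminus K$. On each side of $K_0$, the outward derivative of $f$ is $-|dF|$ and $q-f=\hat u$. On each side of $K_1$, both signs are reversed. Hence
\[
\int\chi\,\nabla f\cdot\nabla(q-f)=-\int(q-f)\nabla\chi\cdot\nabla f-\int_K\chi\,|dF|\,(\hat u_++\hat u_-),
\]
where $\hat u_\pm$ are the traces from the two sides. The first term on the right is $O(\delta)$. By (M2) and \eqref{eq:hat}, $\hat u_++\hat u_-\le0$. Letting $\delta\to0$ and expanding the square, we obtain
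\[
E_{g_0}(u,\varphi)-E_{g_0}(u_0,f)=\int|\nabla(q-f)|^2+2\int_K|dF|\,|\hat u_++\hat u_-| .
\]
For a minimizer both terms vanish. Then $q-f$ is locally constant on $M\setminus K$ and changes sign across $K\setminus\Gamma$. Since $M\setminus\Gamma$ is connected, (M3) gives $q=f$. Thus $(u,\varphi)=(u_0,f)$.
\end{proof}

\begin{proposition}\label{prop:persist}
Let $(g_0,f)$ be a model and let $g_j\to g_0$ in $C^2$. Let $(u_j,\varphi_j)$ be truncated minimizers of $E_{g_j}$. Then $(u_j,\varphi_j)\to(u_0,f)$ in $L^2$. For large $j$, the pair $(u_j,\varphi_j)$ defines a $\Z/2$ harmonic $1$-form on $(M,g_j)$ as in Lemma~\ref{lem:form}.
\end{proposition}

\begin{proof}
Every weak subsequential limit minimizes $E_{g_0}$. So the convergence follows from Lemma~\ref{lem:coer} and Rellich's theorem. In flat trivializations over the interior of $N$, the section $u_j$ is a minimizer. Outside $N$, the function $\varphi_j$ is harmonic. It remains to treat $\partial N$.

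Let $U$ be a small ball centered on $\partial N_0$, disjoint from $K\cup N_1$, on which $f>2c>0$. Let $0\le\eta\in C_0^\infty(U)$ and $t>0$. Add $t\eta$ to $\varphi_j$, and move $u_j$ a distance $t\eta$ toward the infinite end of the leg containing $u_0$. The result is a competitor, whose function $q$ is $q_j+t\eta$. Hence $q_j$ is superharmonic on $U$.

The functions $(2c-q_j)_+$ are therefore subharmonic, and they tend to zero in $L^2(U)$. So they tend to zero uniformly on a smaller ball, where $q_j\ge c$ for large $j$. On that ball $u_j$ lies on the leg of $u_0$, away from the vertex. Variations of both signs are now allowed, and $q_j$ is harmonic there. The same argument applies to $1-q_j$ along $\partial N_1$.

We have covered $M$ by finitely many fixed domains carrying minimizers as in Lemma~\ref{lem:form}. They are nonconstant for large $j$, by the $L^2$ convergence.
\end{proof}

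\section{Construction of models}\label{sec:models}

We call a point of $\Gamma$ \emph{tetrahedral} if near it the model is the product of a $3$-dimensional one with an $(n-3)$-manifold, and the $3$-dimensional factor has the following form in normal coordinates. The symmetry group of the tetrahedron acts isometrically and permutes the components $u_0^i$, and $\{u_0^i>0\}=C_i$.

\begin{lemma}\label{lem:tet}
At a tetrahedral point of a model, every tangent map of $u_0$ is a positive multiple of $h$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coer}, $u_0$ is a minimizer. A tangent map $w$ is nonzero, homogeneous, equivariant, and independent of the last $n-3$ variables. Its component $w^i$ is nonnegative and harmonic on $C_i$, and vanishes elsewhere. So $w^i$ restricts to a first Dirichlet eigenfunction on $C_i\cap S^2$.
\end{proof}

\subsection{Two symmetric models}\label{ssec:sym}

Place $a_1,\dots,a_4$ in the equator of the round $S^3$. Let $D_i$ be the set of points closer to $a_i$ than to the other three, and let $L=\bigcup\partial D_i$. Then $L$ consists of six walls, which meet in threes along a graph $\Gamma_L$. The graph has four edges, each joining the two poles.

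Let $X$ be $S^3$ with small equal balls about the $a_i$ removed. Give it a metric with tetrahedral symmetry, round near $L$ and a product near $\partial X$. Let $f_X$ be harmonic off $L$, equal to $0$ on $L$ and to $\frac12$ on $\partial X$. It is Lipschitz because the cells $D_i$ are convex. By reflection and Hopf's lemma, near the interior of a wall it is the absolute value of a harmonic function with nonzero gradient.

The double of $X$ is the connected sum of three copies of $S^1\times S^2$. Put $f=f_X$ on one half and $f=1-f_X$ on the other. With trivial bundles, and $D_i$ sent to the $i$-th leg, this is a model. A meridian of an edge satisfies (M3), and the poles are tetrahedral points.

For the second model we use Thurston's compact hyperbolic manifold $Y$ with geodesic boundary~\cite[Section 3.3]{Th}. It is glued from two regular truncated tetrahedra with dihedral angle $\pi/6$. Its universal cover is tiled by the images of one truncated tetrahedron under the group generated by reflections in the four hexagonal faces. Every symmetry of a tile extends to the tiling.

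Divide each tile into four cells, according to the nearest truncation plane. The walls between the cells descend to a complex $K_0\subset Y$. Let $f$ be harmonic off $K_0$, equal to $0$ on $K_0$ and to $\frac12$ on $\partial Y$. Its lift is invariant under all symmetries of the tiling. Indeed, it is obtained by solving the problem in one cell, with Neumann conditions on the hexagonal faces, and reflecting. As before, $f$ is Lipschitz and extends harmonically across each wall by odd reflection.

The reflection group acts simply transitively on the tiles. It transports a numbering of the four cells of one tile to all tiles, consistently across the hexagonal faces. Deck transformations permute the numbers, and this defines the flat bundle in (M2). Doubling as above gives a model on a closed hyperbolic $3$-manifold, with $g_0$ the hyperbolic metric. The centers of the tiles are tetrahedral points.

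\subsection{Models on an arbitrary manifold}

\begin{proposition}\label{prop:model}
Every closed connected manifold of dimension $n\ge3$ carries a model with a tetrahedral point.
\end{proposition}

\begin{proof}
\emph{Step 1: The complex.} Take an arc inside one cell $D_i$ which joins interior points of two of its walls. Remove small discs about the endpoints from $L$, and add a thin tube around the arc. This leaves $D_i$ connected and joins the two cells lying behind those walls.

We do this three times, with disjoint arcs. Two tubes inside $D_4$ join $D_1$ to $D_2$ and to $D_3$. One tube inside $D_1$ joins $D_2$ to $D_4$. The resulting complex $L'$ has connected complement and agrees with $L$ near $\Gamma_L$. Over a neighborhood of $L'$ we take the flat bundle of stars which is trivial near $L$, and which is glued by the transposition $(ij)$ along the tube joining $D_i$ to $D_j$. Each local side of $L'$ is then assigned a leg, and opposite sides are assigned different legs.

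After deleting a small ball from the complement, we have $L'\subset B^3$. Embed two disjoint copies of $B^3\times S^{n-3}$ in a coordinate ball of $M$. If $n=3$, omit the sphere factor here and below. Let $K_0,K_1$ be the copies of $L'\times S^{n-3}$, and let $\Gamma$ be the union of the copies of $\Gamma_L\times S^{n-3}$. Then $M\setminus K$ is connected.

\smallskip
\emph{Step 2: The function.} The function $f_X$ has no critical points in $X\setminus L$ close to $L$. Otherwise, take a sequence of them tending to $L$, rescale by the distance to $L$, and normalize the value at the critical point to be $1$. By the boundary Harnack principle, the limit is a positive harmonic function with zero boundary values on a half-space, a wedge or a trihedral cone. Such a function is homogeneous of positive degree, so it has no critical point. This is a contradiction.

Near $K_e$, define $f$ by
\[
|f-e|=\chi f_X+(1-\chi)\dist(\cdot,L'),
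\]
where the cutoff $\chi$ equals $1$ near $\Gamma_L$ and is supported away from the tubes. Near each point of $K\setminus\Gamma$ this is the absolute value of a smooth submersion. For small $\varepsilon$, the set $N_e=\{|f-e|\le\varepsilon\}$ is a compact neighborhood of $K_e$, and $f$ has no critical points in $N_e\setminus K_e$. So $N_e\setminus K_e$ is a collar, and the closure $W$ of $M\setminus N$ is a connected cobordism.

Extend $f$ over $W$ as a Morse function with values in $[\varepsilon,1-\varepsilon]$, with critical values ordered by index, and with no critical points of index $0$ or $n$~\cite{Mil}. Let $\Sigma$ be a regular level which separates the critical points of index $1$ from the others. On either side, $W$ is obtained from $\Sigma$ by attaching handles of index at least $2$. Hence $\Sigma$ is connected.

Let $P$ be the union of $\Gamma$ and the critical points. On $M\setminus P$ the local forms $\pm df$, continued smoothly across $K$, define a line bundle $\I$ and a closed nowhere vanishing $\I$-valued form $v$. Choose a metric $g_1$ on $M$ which is the product of round metrics near $\Gamma$. Near each critical point, take $g_1$ to be a flat metric in Morse coordinates for which $f$ is harmonic. This is possible because the Hessian is indefinite. Then $v$ is $g_1$-harmonic near $P$.

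It remains to make $v$ harmonic everywhere without changing the metric near $P$. For this we follow Calabi~\cite{Cal}.

\smallskip
\emph{Step 3: Closed transversals.} On the double cover $\widehat M$ of $M\setminus P$ defined by $\I$, the form $v$ is an ordinary closed $1$-form. Call a path $\gamma$ \emph{positive} if $v(\gamma')>0$. We claim that every point of $\widehat M$ lies on a positive loop.

Consider the trajectories of the vector field $g_1$-dual to $v$. Those which tend to a critical point fill a null set, since $f$ has no local extrema in $W$. Near $\Gamma$ the field is bounded and divergence free, so its total flux into the $\delta$-neighborhood of $\Gamma$ is $O(\delta)$. Hence the trajectories which tend to $\Gamma$ also fill a null set. Every other trajectory rises to $K_1$, crosses it, descends to $K_0$, crosses it, and so on, in both time directions. In particular it repeatedly crosses the lift $\Sigma^+$ of $\Sigma$ on which $v=df$.

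Given $x\in\widehat M$, bend a nearby trajectory of this kind so that it passes through $x$ and stays positive. Follow it backward until it is just above $\Sigma^+$, and forward until it is just below $\Sigma^+$. Since $\Sigma^+$ is connected, the two ends can be joined by a positive path in a product neighborhood of $\Sigma^+$. This proves the claim.

\smallskip
\emph{Step 4: The metric.} In this step, forms of degree $n-1$ and $n-2$ are also twisted by the orientation bundle of $M$. We first show that the closed form $*_1v$ is exact on a punctured neighborhood of $P$. Near a critical point this is the Poincar\'e lemma. A punctured regular neighborhood of $\Gamma$ retracts to its boundary $Q$, a closed orientable $(n-1)$-manifold. Each component of $Q$ contains a meridian of $\Gamma$, along which $\I$ has holonomy $-1$. Therefore
\[
H^{n-1}(Q;\I)\cong H_0(Q;\I)=0 .
\]
Cutting off a primitive, we get a closed $\I$-valued $(n-1)$-form $\xi_0$ on $M\setminus P$ which equals $*_1v$ near $P$. Thus $v\wedge\xi_0>0$ outside a compact subset $A$ of $M\setminus P$.

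A thin tube around a positive loop carries a closed Thom form $\tau$ with $v\wedge\tau\ge0$, and with strict inequality along the loop. It pushes down to a compactly supported $\I$-valued form on $M\setminus P$ with the same properties. By Step 3, finitely many such forms satisfy $v\wedge\sum\tau>0$ on $A$. For large $C$, the closed form $\xi=\xi_0+C\sum\tau$ satisfies $v\wedge\xi>0$ on $M\setminus P$, and $\xi=*_1v$ near $P$.

The line field $\ker\xi$ is transverse to $\ker v$. By a partition of unity, choose a metric $g'$, equal to $g_1$ near $P$, for which they are orthogonal. Then $*'v=\lambda\xi$ with $\lambda>0$, and $\lambda=1$ near $P$. For the metric $g_0=\lambda^{-2/(n-2)}g'$ we have $*v=\xi$, so $v$ is harmonic.

Thus $(g_0,f)$ is a model. Near $\Gamma$ it is the product of $(X,f_X)$ with $S^{n-3}$, so it has tetrahedral points.
\end{proof}

\section{Proof of the main results}\label{sec:main}

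We begin with Theorem B, on which Theorems A and C depend.

\subsection{Proof of Theorem B}

Suppose the conclusion fails along a subsequence. After rescaling and passing to a diagonal subsequence, we may assume that the metrics converge to the Euclidean metric and that $u_j\to h$ locally uniformly on $\R^n$.

The order of $h$ is at most $\alpha<2$ at every point. Off $\{0\}\times\R^{n-3}$, its tangent maps depend on at most two variables. By Lemma~\ref{lem:half} the order there is a half-integer, hence at most $\frac32$.

Let $\sigma\subset\R^3$ be the solid tetrahedron with vertices $a_i$, let $\sigma_i$ be the face opposite to $a_i$, and let $J=[0,1]^{n-3}$. On $\sigma_i$ we have $a_i\cdot x=-\frac13$, whereas $a_i\cdot x\ge0$ on $\overline{C_i}$. So $h^i$ vanishes near $\sigma_i\times J$, and $h$ has order at most $\frac32$ on this set. By Lemma~\ref{lem:clean} and compactness, for large $j$ the closed set
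\[
A_i=\overline{\{u_j^i>0\}}
\]
is disjoint from $\sigma_i\times J$, for each $i$. By upper semicontinuity, we may also assume that $u_j$ has order less than $2$ throughout $\sigma\times J$. Fix such a $j$.

The four sets $A_i$ cover $\sigma\times J$, because $\{u_j=0\}$ has empty interior. Let $y\in J$ and $I\subset\{1,2,3,4\}$. The face of $\sigma\times\{y\}$ spanned by the vertices $a_i$ with $i\in I$ misses $A_k$ for every $k\notin I$. So it is covered by the sets $A_i$ with $i\in I$. This is the hypothesis of the lemma of Knaster, Kuratowski and Mazurkiewicz~\cite{KKM}. That lemma gives a point
\[
p_y\in(\sigma\times\{y\})\cap A_1\cap A_2\cap A_3\cap A_4 .
\]

Suppose $u_j$ had order at most $\frac32$ at $p_y$. By Lemma~\ref{lem:clean}, applied to a constant sequence of maps, a tangent map at $p_y$ would have four nonzero components. Lemma~\ref{lem:liou} excludes this. Therefore
\[
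\tfrac32<\ord(p_y)<2,
\]
and $p_y$ is irregular by the local part of Lemma~\ref{lem:form}. The set of irregular points thus projects onto $J$. So it has positive $(n-3)$-dimensional measure, contrary to our assumption. \qed

\subsection{Proof of Theorem A}

Let $(g_0,f)$ be the model of Proposition~\ref{prop:model}, and let $g_j\to g_0$ in $C^2$. By Proposition~\ref{prop:persist}, for large $j$ the minimizers of $E_{g_j}$ define $\Z/2$ harmonic $1$-forms, and $u_j\to u_0$ near a tetrahedral point. By Lemma~\ref{lem:tet} and Theorem B, the irregular points of these forms have positive $(n-3)$-dimensional measure for large $j$. The sequence was arbitrary, so the conclusion holds on a $C^2$-neighborhood of $g_0$. \qed

\subsection{Proof of Theorem C}

The preceding proof applies to any model with a tetrahedral point. The second model of Section~\ref{ssec:sym} gives (1).

For (2), use the first model. Let $\Theta$ be the graph with two vertices joined by four edges of length $1$. The bundles of stars are trivial, and $M\setminus N$ has four components, one for each edge. A truncated competitor is therefore a map $M\to\Theta$. The model map induces an isomorphism of fundamental groups.

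For $g$ near $g_0$, the minimizer of Proposition~\ref{prop:persist} is uniformly close to the model map, by (F1). So it is homotopic to that map, and it is locally energy minimizing as a map to $\Theta$. Its lift is the required equivariant harmonic map to the universal cover of $\Theta$. \qed

\begin{remark}\label{rem:flat}
The graph $\Theta$ is the rescaled limit of symmetric hyperbolic four-holed spheres with long geodesic boundary. So the action in (2) lies in the Morgan--Shalen boundary of the $\mathrm{SL}(2,\mathbb C)$ character variety. Along a sequence of representations tending to such a boundary point, the rescaled harmonic metrics converge to the equivariant harmonic map to the tree~\cite{DDW}. He, Wentworth and Zhang~\cite{HWZ} identify the form of this map with the limit in Taubes's compactness theorem. By these results, irregular points occur stably among limits of flat connections.
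\end{remark}

\subsection{Proof of Theorem D}

Repeat the proof of Proposition~\ref{prop:model} with three points $a_i$, equally spaced on a great circle of $S^3$. Now $L$ consists of three discs with a common unknotted boundary circle $\Gamma_L$. Two tubes make the complement connected: one inside $D_3$ joining $D_1$ to $D_2$, and one inside $D_1$ joining $D_2$ to $D_3$.

Identify a neighborhood of $\Gamma_L$ with $S^1\times\{z\in\mathbb C:|z|<1\}$, so that $L=\{\mathrm{Re}\,z^{3/2}=0\}$. There, use the flat metric and the function $|\mathrm{Re}\,z^{3/2}|$ in place of the round metric and $f_X$. The rest of the construction is unchanged.

We obtain a metric and a harmonic $\I$-valued form which equals $d\,\mathrm{Re}\,z^{3/2}$ near $\Gamma$, and which has finitely many ordinary zeros elsewhere. It is a $\Z/2$ harmonic $1$-form with branch set $\Gamma$ and the stated decay. For $n=3$, $\Gamma$ consists of two unknots in disjoint balls. \qed

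\end{document}
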